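\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Uniqueness for the KdV equation]{The sharp threshold $H^{-3/4}(\R)$
for uniqueness of weak solutions of the Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that distributional solutions of the Korteweg-de Vries equation in
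$C([0,T];H^s(\R))$ are determined by their initial data if and only if
$s>-3/4$. For $s>-3/4$ we assume only the local square integrability that
gives a meaning to the nonlinear term; this was known for $s\ge0$. At
$s=-3/4$ uniqueness holds under slightly better integrability in time, and
without it every datum has infinitely many solutions. The new ingredients are
a modulation estimate for the Airy equation with an $L^1$ source, and a convex
integration scheme in which one source drives wave packets of many frequencies.
\end{abstract}

\maketitle

\section{Introduction}

For which $s$ is a solution $u\in C([0,T];H^s)$ of the Korteweg-de Vries (KdV)
equation
\begin{equation}\label{kdv}
u_t+u_{xxx}-3(u^2)_x=0,\qquad u(x,0)=\phi(x)\in H^s(\R),
\end{equation}
determined by its datum? Christ, Colliander and Tao \cite{CCT} raised this
question when they constructed local solutions in $H^{-3/4}$. We answer it
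here for real-valued solutions.

The existence theory is complete. Bourgain \cite{Bo} proved global
well-posedness in $L^2$. The range $s>-3/4$ was treated locally by Kenig, Ponce
and Vega \cite{KPV} and globally by Colliander, Keel, Staffilani, Takaoka and
Tao \cite{CKSTT}. The endpoint $H^{-3/4}$ is the subject of Guo \cite{Guo} and
Kishimoto \cite{Ki}. Killip and Vi\c san \cite{KV} extended the smooth flow to
a continuous flow $\cS(t)$ on $H^{-1}$, which is optimal by Molinet \cite{Mo}.
For $s<0$ these works give uniqueness in an auxiliary space, or among limits of
smooth solutions as in \cite[Theorem 1.1(b)]{Guo}. Yet by local smoothing
\cite{BK,KV} the solutions are locally square integrable, and they satisfy
\eqref{kdv} in the ordinary sense of distributions.

Uniqueness of distributional solutions was proved by Zhou \cite{Zh} for
$s\ge0$; see \cite{BIT} for the circle. Below $L^2$ the known results concern
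other notions of solution. Ouyang \cite{Ou} recently proved uniqueness in
$C_tH^{-1}$ of the Green solutions of Killip, Murphy and Vi\c san \cite{KMV},
which are required to satisfy a family of resolvent identities. That proof
uses a uniqueness theorem of Klaus, Koch and Liu \cite{KKL} for the Gardner
equation. In the opposite direction, Christ \cite{Ch} and Gismondi, Ma, Pathak
and Radu \cite{GMPR} constructed non-unique periodic solutions below $L^2$,
with $u^2$ interpreted in a generalized sense.

By a \emph{weak solution in $H^s$} on an open interval $I$ we mean a real
function
\[
u\in L^\infty_{\loc}(I;H^s(\R))\cap L^2_{\loc}(\R\times I)
\]
that satisfies the equation in $\mathcal D'(\R\times I)$. After a change on a
null set of times it is weakly continuous with values in $H^s$, and we always
use this representative. Our main results are the following.

\begin{theorem}[Uniqueness]\label{thmU}
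Let $u$ be a weak solution in $H^s$ on $I$. Assume that either

(a) $s>-3/4$, or

(b) $s=-3/4$ and $\jb{x}^{-k}u\in L^p_{\loc}(I;L^2(\R))$ for some $p>2$ and
some $k$.

\noindent Then $u(t)=\cS(t-t_0)u(t_0)$ for all $t,t_0\in I$.
\end{theorem}

If $I=(0,T)$ and $u(t)\to\phi$ in distributions as $t\downarrow0$, it follows
that $u(t)=\cS(t)\phi$. So KdV is globally well-posed in $H^s$, $s>-3/4$, with
uniqueness among all weak solutions. The $H^{-3/4}$ solutions of \cite{Guo}
satisfy (b) by Lemma \ref{lemflow}, so (b) characterizes them with no
reference to approximation or to Fourier restriction norms. The next theorem
shows that neither (a) nor the condition $p>2$ can be relaxed.

\begin{theorem}[Non-uniqueness]\label{thmN}
(a) Let $T,\eps>0$ and let $v\in C([0,T];H^{-3/4})$ be any real-valued curve.
There is a weak solution $u\in C([0,T];H^{-3/4})$ with
\[
u(0)=v(0),\qquad \sup_{0\le t\le T}\norm{u(t)-v(t)}_{H^{-3/4}}\le\eps,\qquad
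\sup_{n\in\Z}\int_0^T\!\!\int_n^{n+1}u^2\,dx\,dt<\infty .
\]
In particular every $\phi\in H^{-3/4}$ has infinitely many weak solutions.

(b) For $T=1/3$ there is a nonzero weak solution
$u\in C([0,T];H^{-3/4})\cap L^2(\R\times(0,T))$ with $u(0)=0$.
\end{theorem}

Thus \emph{weak solutions in $C([0,T];H^s)$ are unique if and only if
$s>-3/4$}. By \cite{Ou}, Theorem \ref{thmN} also shows that a distributional
solution with the local smoothing bound need not be a Green solution. We do
not treat the modified KdV equation.

We explain informally where the exponent comes from. Write $u=U_x$, so that
$U_t+U_{xxx}=3u^2$. A wave packet of $U$ with frequency $N$ and $L^2$ norm $b$
crosses a unit interval in time $N^{-2}$ and contributes $b^2$ to $\iint u^2$.
By the dispersive estimate, a source that creates it and then removes it has
$L^1$ norm at least $bN^{-1/4}$. The only source available is $3u^2$. So
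packets can sustain one another when $b\gg N^{-1/4}$, which means that they are
large in $H^{-3/4}$.

For $s>-3/4$ we turn this into a bound for the part of $u$ far from the curve
$\tau=\xi^3$, using frequency-dependent time intervals as in \cite{IKT}. The
bound makes a commutator of Constantin-E-Titi type \cite{CET} vanish, and this
justifies the Gardner transform \cite{Mi}. The remaining step is close in
content to \cite{KKL,Ou}. We give a short direct proof of it, modelled on
Bennewitz's proof \cite{Be} of the Borg-Marchenko theorem.

At $s=-3/4$ small packets fail to sustain one another by a constant factor. We
recover this factor by using one positive source, shaped like a Riesz product,
for many frequencies at once. The framework is that of De Lellis and
Sz\'ekelyhidi \cite{DS}, and concentration in time was used in convex
integration by Cheskidov and Luo \cite{CL}.

Section 2 fixes notation and recalls what we need about $\cS(t)$. Section 3
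contains the dyadic estimates. Theorems \ref{thmU} and \ref{thmN} are proved
in Sections 4 and 5, which are independent of each other.

\section{Notation and Definitions}

We write $\cL=\partial_t+\px^3$ and $\jb x=(1+x^2)^{1/2}$. Norms $L^q$ with no
subscript are taken over space-time. Fix an even smooth function
$0\le\eta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic
$N\ge1$ let $P_{\le N}$ have symbol $\eta(\xi/N)$. Put $P_1=P_{\le1}$,
$P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $f_N=P_Nf$.

For $\Lambda>0$ let $Q_{\le\Lambda}$ have symbol $\eta((\tau-\xi^3)/\Lambda)$
and let $Q_{>\Lambda}=1-Q_{\le\Lambda}$. On $\tilde f(t)=e^{t\px^3}f(t)$ these
act by convolution in $t$. Hence, for $1\le q\le\infty$, they are bounded on
$L^q_tL^2_x$ uniformly in $\Lambda$, and
\begin{equation}\label{Qinv}
Q_{>\Lambda}=\Lambda^{-1}\widetilde Q_\Lambda\cL
\end{equation}
with $\widetilde Q_\Lambda$ also uniformly bounded on $L^q_tL^2_x$.

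We use two known results.

(F1) The Schwartz flow of \eqref{kdv} extends to a jointly continuous flow
$\cS$ on $H^{-1}$, whose trajectories are weak solutions. It restricts to a
continuous flow on $H^s$ for every $s\ge-1$. See \cite{KV}, and \cite{Bo} for
$s\ge0$.

(F2) If $\phi\in H^{-3/4}$ and $u=\cS(t)\phi$, then on an interval $J\ni0$
whose length depends only on $\norm\phi_{H^{-3/4}}$,
\begin{equation}\label{guo}
\norm{u_N}_{L^\infty_xL^2_t(J)}\les_\phi N^{-1/4},\qquad
\norm{u_N}_{L^6_t(J)L^\infty_x}\les_\phi N^{3/4}.
\end{equation}
This is Theorem 1.1 together with Proposition 3.3 of \cite{Guo}.

\begin{lemma}\label{lemflow}
Let $\phi\in H^{-3/4}$, $u=\cS(t)\phi$, and let $J$ be any bounded interval.
Then \eqref{guo} holds, $u\in L^\infty_xL^{9/4}_t(J)$, and
$\jb x^{-1}u\in L^{9/4}_t(J)L^2_x$.
\end{lemma}
\begin{proof}
By (F1) we can cover $J$ by finitely many intervals as in (F2). Interpolating
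\eqref{guo} with $\norm{u_N}_{L^\infty}\les N^{5/4}$ gives
$\norm{u_N}_{L^\infty_xL^{9/4}_t}\les N^{-1/12}$, which is summable. The last
claim follows from Minkowski's inequality.
\end{proof}

No growth condition is needed in Theorem \ref{thmU}(a), because the equation
provides one.

\begin{lemma}\label{lemgrowth}
If $u$ is a weak solution in $H^{-1}$ on $I$, then
$\jb x^{-1}u\in L^2_{\loc}(I;L^2)$.
\end{lemma}
\begin{proof}
Let $0\le\chi\in C_c^\infty(I)$ and
$\varphi_n(x)=\int_{-\infty}^x(\eta(y-n)-\eta(y))\,dy$. Then
$\varphi_n\in C_c^\infty$ and $\norm{\varphi_n}_{H^4}\les\jb n^{1/2}$. Testing
the equation with $\chi\varphi_n$ gives
\[
3\iint\chi u^2\big(\eta(x-n)-\eta(x)\big)
=\iint u\,(\chi'\varphi_n+\chi\varphi_n''')=O(\jb n^{1/2}).
\]
Multiply by $\jb n^{-2}$ and sum over $n\in\Z$.
\end{proof}

After shrinking $I$ and lowering $s$ if necessary, we may therefore assume in
both cases of Theorem \ref{thmU} that
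\begin{equation}\tag{H}
\begin{gathered}
I\text{ is bounded},\qquad u\in L^\infty(I;H^s),\qquad
\jb x^{-k}u\in L^p(I;L^2),\\
-\tfrac34\le s\le0,\qquad p\ge2,\qquad k\geq 1,\qquad
\eps_0:=s+\tfrac34+\tfrac{p-2}8>0 .
\end{gathered}
\end{equation}
We put $\alpha(x)=\jb x^{-2k}$.

\section{Dyadic Trilinear Estimates}

The first estimate is linear. It measures how well a solution with an $L^1$
source follows the Airy flow over a time $h$.

\begin{lemma}\label{lemvar}
Let $\cL f=g+H$, where $f,g,H$ have compact support in $t$ and spatial
frequencies in $M/2\le|\xi|\le2M$, and where $g\in L^1$ and $H\in L^2$. Then
for all $h>0$,
\begin{align*}
\frac1h\int\norm{\tilde f(t+h)-\tilde f(t)}_{L^2_x}^2\,dt
&\les M^2\norm f_{L^2}^2+M^{-2}\norm H_{L^2}^2\\
&\qquad+(Mh)^{-1/4}\norm f_{L^\infty_tL^2_x}\norm g_{L^1}.
\end{align*}
\end{lemma}
\begin{proof}
By Bernstein's inequality $\tilde f$ is absolutely continuous in $L^2_x$, with
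derivative $\tilde g+\tilde H$. Put $b=\norm f_{L^\infty_tL^2_x}$,
$\mu=\norm g_{L^1}$ and $\mu_0=b(Mh)^{1/4}$; we may assume $b>0$. By averaging,
there is a translate of $M^{-2}\Z$ over which the sum of
$\norm{f(t)}_{L^2_x}^2$ is at most $M^2\norm f_{L^2}^2$. Add at most
$\mu/\mu_0$ points to it, so that the resulting intervals $J_j=[t_j,t_{j+1})$
satisfy $\mu_j:=\norm g_{L^1(\R\times J_j)}\le\mu_0$. Then
\[
\sigma_j:=\norm{f(t_j)}_{L^2_x}+\norm{f(t_{j+1})}_{L^2_x}
+\norm H_{L^1_t(J_j)L^2_x}
\]
satisfies
\begin{equation}\label{sigma}
\sum_j\sigma_j^2\les M^2\norm f_{L^2}^2+M^{-2}\norm H_{L^2}^2+b^2\mu/\mu_0 .
\end{equation}

Write $1_{J_j}\tilde f=\gamma_j+\beta_j$ with
$\gamma_j(t)=\int_{-\infty}^t1_{J_j}\tilde g$. The $L^2_x$-valued function
$\beta_j$ vanishes for $t<t_j$ and has total variation at most $\sigma_j$.
With $\Delta_hF(t)=F(t+h)-F(t)$, it follows that
$\int\norm{\Delta_h\beta_j}_{L^2_x}^2dt\le h\sigma_j^2$. Since
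$1_{J_j}\tilde f$ vanishes for large $t$, we also have
$\norm{\gamma_j(+\infty)}_{L^2_x}\le\sigma_j$.

By van der Corput's lemma the function
$\mathcal K(t,t')=\langle\tilde g(t),\tilde g(t')\rangle_{L^2_x}$ obeys
\[
|\mathcal K(t,t')|\les(M|t-t'|)^{-1/2}\norm{g(t)}_{L^1_x}\norm{g(t')}_{L^1_x}.
\]
Therefore
\begin{align*}
\frac1h\int\norm{\Delta_h\gamma_j}_{L^2_x}^2dt
&=\iint_{J_j\times J_j}\Big(1-\frac{|t-t'|}h\Big)_+\mathcal K\,dt\,dt'\\
&=\norm{\gamma_j(+\infty)}_{L^2_x}^2
-\iint_{J_j\times J_j}\min\Big(1,\frac{|t-t'|}h\Big)\mathcal K\,dt\,dt'\\
&\les\sigma_j^2+(Mh)^{-1/2}\mu_j^2 .
\end{align*}
For each $t$, at most two of the terms $\Delta_h(1_{J_j}\tilde f)(t)$ are
nonzero. So we may sum in $j$, using \eqref{sigma} and
$\sum\mu_j^2\le\mu_0\mu$. The choice of $\mu_0$ gives the result.
\end{proof}

In the rest of this section $u$ is a weak solution satisfying (H),
$\chi\in C_c^\infty(I)$, and
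\[
f=\chi(t)\alpha(x)u .
\]
Note that $f\in L^2$ and $\norm{f_M}_{L^\infty_tL^2_x}\les M^{-s}\le M^{3/4}$.

\begin{proposition}[high modulations]\label{propmod}
There are numbers $\nu_M$ with $\sum_M\nu_M^2<\infty$ such that for all
$M\ge2$ and $\Lambda>0$,
\[
\norm{f_M}_{L^2}\le\nu_M,\qquad
\norm{Q_{>\Lambda}f_M}_{L^2}\le\nu_M\,(M^2/\Lambda)^{3/8}.
\]
\end{proposition}
\begin{proof}
We have $\cL f=\px g^1+g^0+\px^2h^2+\px h^1+h^0$, where the superscripts are
labels and
\begin{gather*}
g^1=3\chi\alpha u^2,\qquad g^0=-3\chi\alpha'u^2,\\
h^2=3\chi\alpha'u,\qquad h^1=-3\chi\alpha''u,\qquad
h^0=(\chi'\alpha+\chi\alpha''')u .
\end{gather*}
By (H), $h^j\in L^2$, and
$\mu(t)=\norm{g^0(t)}_{L^1_x}+\norm{g^1(t)}_{L^1_x}$ belongs to $L^{p/2}$. Put
\[
g=1_{\{\mu(t)>M^{1/4}\}}P_M(\px g^1+g^0),\qquad H=\cL f_M-g .
\]
The inequalities of Chebyshev and Bernstein give
\[
\norm g_{L^1}\les M^{1-(p-2)/8},\qquad
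M^{-4}\norm H_{L^2}^2\les M^{-3/4}+\sum_j\norm{P_Mh^j}_{L^2}^2 .
\]
Let $\nu_M^2$ be a large multiple of
$\norm{f_M}_{L^2}^2+\sum_j\norm{P_Mh^j}_{L^2}^2+M^{-3/4}+M^{-\eps_0}$. This is
summable because $\eps_0>0$. For $M^2|h|\le1$, Lemma \ref{lemvar} yields
\[
\norm{\Delta_h\tilde f_M}_{L^2}\les\nu_M(M^2|h|)^{3/8},
\]
and for $M^2|h|\ge1$ this bound is trivial. Finally,
$e^{t\px^3}Q_{>\Lambda}f_M$ is an average of $-\Delta_h\tilde f_M$ against a
Schwartz function of $\Lambda h$.
\end{proof}

The gain $3/8$ exceeds the loss $1/4$ in the embedding of $L^4_x$ into
$L^\infty_x$ at a given frequency. This is the basis of the next estimate.

\begin{proposition}[commutator]\label{propcomm}
For each dyadic $N$ let $\Gamma=\Gamma^{(N)}$ be a bounded function with
$\cL\Gamma=g+\px h$, where, uniformly in $N$,
\begin{equation}\label{Gamma}
\norm\Gamma_{L^\infty_tL^4_x}+\norm\Gamma_{L^2_tH^1_x}\les1,\qquad
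\norm g_{L^1}+\norm h_{L^2}\les N^{1/4}.
\end{equation}
Then $\iint\big(P_{\le N}(f^2)-(P_{\le N}f)^2\big)\Gamma\to0$ as $N\to\infty$.
\end{proposition}
\begin{proof}
Expand $f$, $f$, $\Gamma$ in dyadic pieces of frequencies $N_1\le N_2=M$ and
$N_3$. The terms with $M\le N/4$ cancel. We claim that for $M\ge N/2$ and $N$
large,
\begin{equation}\label{tri}
\Big|\iint f_{N_1}f_M\Gamma_{N_3}\Big|\les
N_3^{-1/8}\nu_{N_1}\nu_M+M^{-1/8},
\end{equation}
where we set $\nu_1=1$. The proof applies equally when $P_{\le N}$ acts on some
of the factors. The integral vanishes unless we are in one of two cases:
\[
\text{(A)}\quad N_1\sim M,\ N_3\les M;\qquad\qquad
\text{(B)}\quad N_1\le M/16,\ N_3\sim M .
\]
So the sum of all the terms is
$O\big(\sum_{M\gtrsim N}(\nu_M^2+M^{-1/8}\log^2M)\big)$, which tends to $0$.

To prove \eqref{tri} we use
\[
\norm{\Gamma_{N_3}}_{L^\infty}\les N_3^{1/4},\qquad
\norm{\Gamma_{N_3}}_{L^2}\les N_3^{-1},\qquad
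\norm{f_{N_1}}_{L^\infty}+\norm{Q_{\le\Lambda}f_{N_1}}_{L^\infty}\les N_1^{5/4}.
\]
If $N_3=1$ the integral is $O(\nu_{N_1}\nu_M)$, and if $N_1=1$ it is
$O(M^{-1})$. Otherwise put $\Lambda=N_1MN_3/32$. When the three space-time
frequencies add up to zero, $\sum(\tau_i-\xi_i^3)=-3\xi_1\xi_2\xi_3$. Hence the
integral vanishes if $Q_{\le\Lambda}$ is applied to all three factors, and it
equals $T_1+T_2+T_3$ with
\begin{gather*}
T_1=\iint Q_{>\Lambda}f_{N_1}\cdot f_M\cdot\Gamma_{N_3},\qquad
T_2=\iint Q_{\le\Lambda}f_{N_1}\cdot Q_{>\Lambda}f_M\cdot\Gamma_{N_3},\\
T_3=\iint Q_{\le\Lambda}f_{N_1}\cdot Q_{\le\Lambda}f_M\cdot
Q_{>\Lambda}\Gamma_{N_3}.
\end{gather*}
Since $N_1^2/\Lambda\les N_3^{-1}$, Proposition \ref{propmod} gives
$|T_1|\les N_3^{-3/8+1/4}\nu_{N_1}\nu_M$. In case (A) the same bound holds for
$T_2$. In case (B) we have $M^2/\Lambda\sim N_1^{-1}$, and
\[
|T_2|\les N_1^{5/4}\cdot N_1^{-3/8}\cdot M^{-1}\le M^{-1/8}.
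\]
For $T_3$, \eqref{Qinv} and \eqref{Gamma} give
$Q_{>\Lambda}\Gamma_{N_3}=G_1+G_2$ with
\[
\norm{G_1}_{L^1_tL^2_x}\les\Lambda^{-1}N_3^{1/2}M^{1/4},\qquad
\norm{G_2}_{L^2}\les\Lambda^{-1}N_3M^{1/4}.
\]
Apply Bernstein's inequality to the factor of lowest frequency. Put the first
factor in $L^\infty_tL^2_x$, and the second in $L^\infty_tL^2_x$ or in $L^2$,
respectively. In both cases (A) and (B) we obtain
\[
|T_3|\les\min(N_1,N_3)^{1/2}\Lambda^{-1}M^{1/4}
\big((N_1M)^{3/4}N_3^{1/2}+N_1^{3/4}N_3\big)\les M^{-1/4}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thmU}}

Let $A$ exceed the $L^\infty(I;H^{-3/4})$ norms of the solutions under
consideration. For $K=K(A)$ large, put
\[
\Sigma=\{\kappa\in\mathbb C:\ |\kappa|\ge K,\
|\operatorname{Re}\kappa|\ge|\kappa|/4\}.
\]

\begin{lemma}[Riccati equation]\label{lemric}
Let $\kappa\in\Sigma$ and $\norm q_{H^{-3/4}}\le A$. The equation
\begin{equation}\label{ric}
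w_x+2\kappa w+w^2=q
\end{equation}
has a unique solution $w=w[q]$ with $\norm w_{H^{1/4}}\le CA$, where $C$ is
absolute. It satisfies $\norm w_{L^2_x}\le1$. The map $q\mapsto w[q]$ is
smooth, Lipschitz and weakly sequentially continuous. With $v=\kappa+w$, the
operators $\px\pm2v$ have inverses whose kernels are $O(e^{-|x-y|})$.
\end{lemma}
\begin{proof}
On $\Sigma$ we have $|i\xi+2\kappa|\sim|\xi|+|\kappa|$. So
$(\px+2\kappa)^{-1}$ maps $H^{-3/4}\to H^{1/4}$ with norm $O(1)$,
$L^2\to H^{1/4}$ with norm $O(|\kappa|^{-3/4})$, and $H^{-3/4}\to L^2$ with
norm $O(|\kappa|^{-1/4})$. As $H^{1/4}\subset L^4$, the contraction principle
applies to $w=(\px+2\kappa)^{-1}(q-w^2)$. Weak continuity follows from
uniqueness and the local compactness of $H^{1/4}\subset L^2$. Up to sign, the
kernels are $\exp(\mp2\int_y^xv)$ restricted to the half-line on which it
decays, and $|\int_y^xw|\le|x-y|^{1/2}$.
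\end{proof}

\begin{proposition}[Gardner equation]\label{propG}
Let $u$ be a weak solution satisfying (H), and let $\kappa\in\Sigma$. Then
$w=w[u(t)]$ satisfies, in distributions,
\begin{equation}\label{gardner}
\cL w=\px(2w^3+6\kappa w^2).
\end{equation}
\end{proposition}
\begin{proof}
Fix $\varphi\in C_c^\infty(\R\times I)$ and $\chi\in C_c^\infty(I)$ with
$\chi=1$ near the time support of $\varphi$. All norms below are taken over a
small neighbourhood of that support, on which $\chi=1$. Constants may depend
on $\kappa$, $u$ and $\varphi$, but not on $N$.

\emph{Step 1. Regularization.} Let $\rho$ be a mollifier in $t$, and put
\[
q=\rho*P_{\le N}u,\qquad r=3\rho*P_{\le N}(u^2)-3q^2,\qquad
\text{so that}\quad \cL q-3(q^2)_x=r_x .
\]
Choose the scale of $\rho$, depending on $N$, so small that $q$ is within $1/N$
of $P_{\le N}u$ in $L^2_tH^{-3/4}_x$, and $\alpha r$ is within $1/N$ of
$3\alpha(P_{\le N}(u^2)-(P_{\le N}u)^2)$ in $L^1$. For any real $m$ and
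$1\le a\le\infty$ we have the standard bound
$\norm{[P_{\le N},\jb x^m]F}_{L^a_x}\les N^{-1}\norm{\jb x^mF}_{L^a_x}$.
Hence, with $f=\chi\alpha u$,
\begin{equation}\label{rcomm}
\norm{\alpha r}_{L^1}\les1,\qquad
\big\|\alpha^2r-3\big(P_{\le N}(f^2)-(P_{\le N}f)^2\big)\big\|_{L^1}\les N^{-1}.
\end{equation}

For the rest of the proof write $w=w[q]$ and $v=\kappa+w$. The function $w$ is
smooth in $t$ with values in $H^\infty$. As $N\to\infty$ it converges to
$w[u]$ in $L^a_tH^{1/4}_x$ for all $a<\infty$. It therefore suffices to show
that
\[
e:=\cL w-\px(2w^3+6\kappa w^2)\quad\text{satisfies}\quad\iint\varphi e\to0 .
\]
From \eqref{ric} and Bernstein's inequality,
\begin{equation}\label{wb}
\norm w_{L^\infty_t(L^2_x\cap L^4_x)}+\norm{\jb x^{-k}w_x}_{L^2}\les1,\qquad
\norm w_{L^\infty}\les N^{1/4}.
\end{equation}
Gardner's identity says that $(\px+2v)e=\cL q-3(q^2)_x=r_x$. Thus
$e=r-2(\px+2v)^{-1}(vr)$, and $\norm{\alpha e}_{L^1}\les N^{1/4}$.

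\emph{Step 2. The dual function.} Let $\Psi=(\px-2v)^{-1}\varphi$. Then
$|\Psi|\les e^{-|x|}$, and
\begin{equation}\label{dual}
\iint\varphi e=-\iint\Psi\,(\px+2v)e=\iint\Psi_x\,r .
\end{equation}
The following bounds remain true after multiplication by any power of $\jb x$.
From $\Psi_x=2v\Psi+\varphi$ and \eqref{wb},
\[
\norm{\Psi_x}_{L^\infty_tL^4_x}+\norm{\Psi_x}_{L^2_tH^1_x}\les1,\qquad
\norm{\Psi_x}_{L^\infty}+\norm{w_x\Psi_x}_{L^2}\les N^{1/4}.
\]
Apply $\cL$ to $\Psi_x-2v\Psi=\varphi$ and use
$\cL(v\Psi)=v\cL\Psi+\Psi\cL w+3\px(w_x\Psi_x)$. This gives
\[
\cL\Psi=6w_x\Psi_x+Z,\qquad
(\px-2v)Z=F:=12vw_x\Psi_x+2\Psi\cL w+\cL\varphi .
\]
Since $\cL w=e+(6w^2+12\kappa w)w_x$, H\"older's inequality yields
$\norm F_{L^1}\les N^{1/4}$. By Lemma \ref{lemric}, $Z$ is $O(N^{1/4})$ in
$L^1_t(L^1_x\cap L^\infty_x)$. So $Z_x=F+2vZ$ is $O(N^{1/4})$ in $L^1$.

Now let $\beta=\alpha^{-2}$ and $\Gamma=\beta\Psi_x$. Then
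\[
\cL\Gamma=\px\big(6\beta w_x\Psi_x+3\beta'\Psi_{xx}\big)
+\beta Z_x-6\beta'w_x\Psi_x+\beta'''\Psi_x .
\]
Thus $\Gamma$ satisfies \eqref{Gamma}, and $\norm\Gamma_{L^\infty}\les N^{1/4}$.
By \eqref{rcomm}, the right side of \eqref{dual} equals
\[
3\iint\big(P_{\le N}(f^2)-(P_{\le N}f)^2\big)\Gamma+O(N^{-3/4}).
\]
This tends to $0$ by Proposition \ref{propcomm}.
\end{proof}

Next we recover the Lax pair. Fix $t_0\in I$ and $\eta_*\in C_c^\infty(\R)$
with integral $1$. For $w=w[u]$ define
\begin{align*}
\vartheta(x,t)&=\int\eta_*(x')\int_{x'}^xw(x'',t)\,dx''\,dx'\\
&\qquad+\int_{t_0}^t\!\!\int\big(\eta_*(2w^3+6\kappa w^2)-\eta_*''w\big)\,dx'\,dt',
\end{align*}
and put $\theta=\kappa x-4\kappa^3t+\vartheta$, $\psi=e^\theta$ and
$v=\kappa+w$. The function $\vartheta$ is continuous, and at $t=t_0$ it depends
only on $u(t_0)$. By \eqref{gardner},
$\vartheta_t=-w_{xx}+2w^3+6\kappa w^2$. In view of \eqref{ric} this means
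\begin{equation}\label{lax}
\theta_x=v,\qquad v_x+v^2=u+\kappa^2,\qquad
\theta_t=(2u-4\kappa^2)v-u_x .
\end{equation}
The identity $w=(\px+2\kappa)^{-1}(u-w^2)$ gives
$\norm{\jb x^{-k}w}_{L^2}\les|\kappa|^{-1}$. Hence
\begin{equation}\label{thetab}
\vartheta\text{ is bounded on compact sets, uniformly in }\kappa\in\Sigma .
\end{equation}

Fix $\kappa_0\in\Sigma$, with corresponding functions $\theta_0,\psi_0,v_0$.

\begin{lemma}[time evolution]\label{lemode}
Let $\zeta=\kappa^2$ and $\mu=\zeta-\kappa_0^2$. The vector $Y=(y,z)^T$ with
$y=\psi/\psi_0$ and $z=\psi\psi_0(v-v_0)$ is continuous and satisfies
$Y_t=BY$ in distributions, where
\[
B=\begin{pmatrix}-4\mu v_0&(2u-4\zeta)\psi_0^{-2}\\
\mu(2u-4\zeta-4\px v_0)\psi_0^2&4\mu v_0\end{pmatrix}.
\]
The matrix $B$ is a polynomial of degree two in $\zeta$ with coefficients in
$L^1_{\loc}(\R\times I)$.
\end{lemma}
\begin{proof}
Let $d=v-v_0$. By \eqref{lax}, $d_x=\mu-d(v+v_0)$. So $d$ is bounded in
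$H^1_{\loc}$ uniformly in $t$. Being weakly continuous in $t$, it is
continuous. Also
\begin{align*}
(\theta-\theta_0)_t&=(2u-4\zeta)d-4\mu v_0,\\
(\theta+\theta_0)_t&=(2u-4\zeta)(v+v_0)+4\mu v_0-2u_x,\\
d_t=\px(\theta-\theta_0)_t&=2u_xd+(2u-4\zeta)d_x-4\mu\px v_0 .
\end{align*}
Thus $\theta,\theta_0,d$ are continuous, lie in $L^\infty_tH^1_{x,\loc}$, and
have time derivatives in $L^2_tH^{-1}_{x,\loc}$. The chain rule holds for such
functions, as one sees by mollifying in $x$. Apply it to
$y=e^{\theta-\theta_0}$ and $z=e^{\theta+\theta_0}d$. The terms $u_xd$ cancel,
and we obtain $Y_t=BY$. The last claim holds because $u$ and
$\px v_0=u+\kappa_0^2-v_0^2$ are in $L^2_{\loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmU}]
Let $u_1=u$ and $u_2(t)=\cS(t-t_0)u(t_0)$. By Lemmas \ref{lemflow} and
\ref{lemgrowth} we may assume that both satisfy (H), each with its own
$s,p,k$. We use a subscript $j=1,2$ for the objects built from $u_j$, and a
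superscript $\pm$ for the parameter $\pm\kappa$. At $t=t_0$ these objects do
not depend on $j$.

Let $\Sigma'$ be a countable dense subset of $\Sigma$. For almost every $x$,
the coefficients of $B_j(x,\cdot)$ are locally integrable in $t$, and
$Y_j^\pm(x,\cdot)$ solves the ordinary differential equation of Lemma
\ref{lemode} for every $\kappa\in\Sigma'$. Fix such an $x$ and any $t\in I$.
The solution matrix $T_j(\zeta)$ from time $t_0$ to time $t$ is entire in
$\zeta$, and $|T_j(\zeta)|\le Ce^{C|\zeta|^2}$.

Let $D(\zeta)$ be the determinant formed by the first rows of $T_1$ and $T_2$.
For $\kappa\in\Sigma'$,
\begin{equation}\label{D}
\frac{\psi_1^+\psi_2^--\psi_1^-\psi_2^+}{\psi_{0,1}\psi_{0,2}}(x,t)
=D(\kappa^2)\det(Y^+,Y^-)(x,t_0).
\end{equation}
The exponentials cancel in the numerator, so by \eqref{thetab} the left side is
bounded uniformly in $\kappa$. On the right,
$\det(Y^+,Y^-)=\psi^+\psi^-(v^--v^+)$, and this Wronskian is independent of $x$
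by \eqref{lax}. At each time its modulus is $\gtrsim|\kappa|$, because
$|\psi^+\psi^-|\sim1$ on $[0,1]$ and $\int_0^1|v^+-v^-|\,dx\ge2|\kappa|-2$.
Hence $|D(\kappa^2)|\les|\kappa|^{-1}$ on $\Sigma'$, and by continuity on
$\Sigma$.

The squares of the points of $\Sigma$ fill a neighbourhood of infinity, apart
from a sector of opening $2\pi-4\arccos\frac14<\frac\pi2$. Since $D$ has order
at most $2$, the Phragm\'en-Lindel\"of principle shows that $D$ is bounded. So
it is constant, and therefore $D\equiv0$.

By \eqref{D} and continuity, $\psi_1^+/\psi_1^-=\psi_2^+/\psi_2^-$ on
$\R\times I$ for $\kappa\in\Sigma'$. Taking logarithmic derivatives gives
$v_1^+-v_1^-=v_2^+-v_2^-=:\mathfrak d$. This function vanishes nowhere, because
the Wronskians are nonzero. By \eqref{lax},
$\mathfrak d_x=-\mathfrak d\,(v_j^++v_j^-)$ for $j=1,2$. Hence $v_1^+=v_2^+$,
and so $u_1=u_2$.
\end{proof}

\section{Proof of Theorem \ref{thmN}}

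Put $\cR[U]=\cL U-3U_x^2$. If $\cR[U]=0$, then $U_x$ solves KdV. We start from
a function with $\cR[U]>0$ and remove $\cR[U]$ by perturbations $V$, using
\begin{equation}\label{RUV}
\cR[U+V]=\cR[U]+\cL V-6U_xV_x-3V_x^2 .
\end{equation}
We write $\norm V_*=\sup_t\norm{V(t)}_{H^{1/4}}$, which controls $V_x$ in
$C_tH^{-3/4}$.

We first work on $\Omega_0=(-1,2)\times J$, where $J$ is a bounded open
interval. Fix $\omega\in C_c^\infty((-1,2))$ with $0\le\omega\le1$ and
$\omega=1$ on $[-\frac12,\frac32]$. A \emph{source} is a nonzero function
$0\le\beta\in C_c^\infty((-\frac14,\frac14)\times J)$. For $\lambda\ge0$ put
\[
F_{\beta,\lambda}(x,t)=\beta(x,t)+\beta(x-1,t)
+\lambda\,\omega(x)\int\beta(x',t)\,dx' .
\]
In the next lemma the first two terms absorb and emit a train of wave packets,
and they come out with almost the same integral. Only the third term is used
up.

\begin{lemma}[one frequency]\label{lemstep}
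There are absolute constants $C_0\ge1$ and $c_1>0$ with the following property.
Let $U$ be smooth on $\overline{\Omega_0}$, let $0<C_0\delta\le\lambda\le1$,
and suppose that $\cR[U]>F_{\beta,\lambda}$ on $\overline{\Omega_0}$. For every
$\gamma>0$ there are $V\in C_c^\infty(\Omega_0)$ and a source $\beta^\sharp$
such that
\begin{gather*}
\cR[U+V]>F_{\beta^\sharp,\lambda-C_0\delta}\ \text{ on }\overline{\Omega_0},
\qquad\iint\beta^\sharp\ge\iint\beta-\gamma,\\
\norm V_{L^\infty_tL^2_x}\le\gamma,\qquad\norm V_*\le C_0\delta^{3/4},\qquad
\iint V_x^2\ge c_1\delta\iint\beta .
\end{gather*}
\end{lemma}
\begin{proof}
Write $F=F_{\beta,\lambda}$, and choose $\sigma>0$ with $\cR[U]\ge F+3\sigma$.

\emph{Step 1. Rearrangement in time.} Divide $J$ into open intervals $J_i$,
$i\ge1$, of equal length $\Delta$. Put
\[
\beta_i(x)=\int_{J_i}\beta\,dt,\qquad B_i=\int\beta_i\,dx,\qquad
b_i(x)=\beta_i(x)+\beta_i(x-1),
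\]
and discard the indices with $B_i=0$. Consider any function
\begin{equation}\label{Gform}
G(x,t)=\sum_i\big(b_i(x)e_i(t)+\lambda B_i\,\omega(x)e_i^*(t)\big),
\end{equation}
where $e_i,e_i^*\in C_c^\infty(J_i)$ are nonnegative with integral $1$. Then
$G$ and $F$ have the same time integral over each $J_i$. So
$K_0=\int_{-\infty}^t(G-F)\,dt'$ belongs to $C_c^\infty(\Omega_0)$, and
$|\px^jK_0|\le C(\beta)\Delta$ for $j\le3$, whatever the choice of $e_i,e_i^*$.
Fix $\Delta$ so small that
\begin{equation}\label{K0}
\cL K_0-6|U_x\px K_0|-9(\px K_0)^2\ge G-F-\sigma,
\end{equation}
and that $K_0$ is negligible in the three bounds claimed for $V$.

Let $N$ be an odd multiple of $\pi$, tending to infinity. In Steps 2 and 3 we
work on one interval $J_i$, with midpoint $t_i$, and we write $B,b,e$ for
$B_i,b_i,e_i$. The symbol $\les$ has an absolute constant and refers to all
large $N$. The symbols $O$ and $o$ may depend on everything except $N$.

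\emph{Step 2. The wave packets.} Put
\[
\ell=(\delta N)^{-1/2},\qquad\tau=\frac B{\delta N^2\ell},\qquad
y=x+3N^2t,\qquad\Phi=Nx+N^3t .
\]
Thus $\ell$ is of order $N^{-1/2}$ and $\tau$ is of order $N^{-3/2}$. Fix
nonnegative functions $\varrho\in C_c^\infty((-1,1))$ and
$\tilde\varrho\in C_c^\infty((-2,2))$ with integral $1$, such that
$\tilde\varrho\ge\frac14$ on $[-1,1]$. Define
\[
e(t)=\frac1\tau\varrho\Big(\frac{t-t_i}\tau\Big),\qquad
h(y)=\frac1\ell\sum_{n\in\Z}\varrho\Big(\frac{y-n}\ell\Big),
\]
and define $\tilde e,\tilde h$ in the same way from $\tilde\varrho$. Let
\[
a(x)=\int_{-\infty}^x\big(\beta_i(x')-\beta_i(x'-1)\big)\,dx' .
\]
Then $0\le a\le B$, $a=B$ on $[\frac14,\frac34]$, and $a$ is supported in
$(-\frac14,\frac54)$. We set
\[
W=A\cos\Phi,\qquad A=\frac{a(x)e(t)h(y)}{3N^2},\qquad
E=B\,\omega(x)\tilde e(t)\tilde h(y).
\]
Since $B/(\tau\ell)=\delta N^2$, we have $|\px^jA|\les\delta\ell^{-j}$ for
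$j\le3$. For the same reason $E\les\delta N^2$ everywhere, and
$E\gtrsim\delta N^2$ on the support of $A$. Now
\begin{gather*}
\cL(Ae^{i\Phi})=e^{i\Phi}\big(A_t-3N^2A_x+3iNA_{xx}+A_{xxx}\big),\\
A_t-3N^2A_x=-a'eh+\frac{ae'h}{3N^2}.
\end{gather*}
Here $N|A_{xx}|\les\delta^2N^2$, while $A_{xxx}$ and $ae'h/N^2$ are
$O(N^{3/2})$. Also $|W_x|\les\delta N$. Hence, with an absolute constant $C_1$,
\begin{equation}\label{West}
\cL W-6|U_xW_x|-9W_x^2\ge-a'eh\cos\Phi-C_1\delta E .
\end{equation}
For each $t$, the support of $W(t)$ has measure $\les\ell$. Therefore
\begin{equation}\label{Wnorm}
\norm W_{L^\infty_tL^2_x}\les\delta\ell^{1/2}\to0,\qquad
\norm W_*\les N^{1/4}\delta\ell^{1/2}=\delta^{3/4}.
\end{equation}

As functions of $t$, the factors $e$, $h$ and $\cos\Phi$ vary on the separated
scales $\tau\gg N^{-2}$ and $\ell N^{-2}\gg N^{-3}$, and $h$ has period
$1/(3N^2)$. Integration by parts in $t$ thus gives, uniformly in $x$,
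\[
\int eh(1-\cos\Phi)\,dt\to1,\qquad
\tau\ell\int e^2h^2\sin^2\Phi\,dt\to\tfrac12\norm\varrho_{L^2}^4 .
\]
The main term of $W_x$ is $-NA\sin\Phi$. Restricting to
$\frac14\le x\le\frac34$, we get from the second limit
\begin{equation}\label{Wmass}
\iint W_x^2\gtrsim\frac{B^2}{N^2\tau\ell}=\delta B .
\end{equation}

Define the new source on $J_i$ by
\[
\beta_i^\sharp(x,t)=\beta_i(x)e(t)h(y)(1-\cos\Phi)\ge0 .
\]
By the first limit, $B_i^\sharp:=\iint\beta_i^\sharp\to B$. Since $h$ has
period $1$ and $N$ is an odd multiple of $\pi$,
\begin{equation}\label{newsource}
beh-a'eh\cos\Phi=\beta_i^\sharp(x,t)+\beta_i^\sharp(x-1,t).
\end{equation}
This identity is what allows the source to be used again.

\emph{Step 3. Concentration onto the packets.} Let $C_2=C_1+1$ and
\[
Z(x,t,y)=b(x)e(t)\big(h(y)-1\big)
+C_2\delta B\,\omega(x)\tilde e(t)\big(\tilde h(y)-1\big).
\]
Regard $y$ for the moment as an independent variable. Then $Z$ is periodic in
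$y$ with mean zero, and we let $\partial_y^{-1}$ be the primitive of mean zero.
Under the substitution $y=x+3N^2t$, the operator $\cL$ corresponds to
$3N^2\partial_y+\mathcal D$, where
$\mathcal D=\partial_t+(\px+\partial_y)^3$. Put
\[
K=\sum_{j=0}^4Z_j,\qquad Z_j=(-\mathcal D)^j(3N^2\partial_y)^{-j-1}Z .
\]
The function $\partial_y^{-1}Z$ is $O(N^{3/2})$. In the sup norm bounds, each
further $\partial_y^{-1}$ or $\px$ costs $O(1)$, each $\partial_y$ costs
$O(N^{1/2})$, and each $\partial_t$ costs $O(N^{3/2})$. So
$Z_j=O(N^{-(j+1)/2})$ and $(\px+\partial_y)Z_j=O(N^{-j/2})$. The sum
telescopes:
$(3N^2\partial_y+\mathcal D)K=Z-3N^2\partial_yZ_5$. After the substitution we
find that $K\in C_c^\infty((-1,2)\times J_i)$ and
\[
\cL K=Z+O(N^{-1/2}),\qquad K=O(N^{-1/2}),\qquad
K_x=\frac Z{3N^2}+O(N^{-1/2}).
\]
Since $|Z|=O(E+N^{3/2})$, we have $K_x=O(N^{-2}E+N^{-1/2})=O(1)$. Consequently
\begin{equation}\label{Kest}
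\cL K-6|U_xK_x|-9K_x^2\ge Z-\delta E-o(1).
\end{equation}
Moreover $\norm K_*\to0$ by interpolation, and $\norm{K_x}_{L^2}\to0$ because
$\tau\to0$.

\emph{Step 4. Conclusion.} Restore the index $i$, and let $C_0\ge C_2+1$. In
\eqref{Gform} take $e_i$ from Step 2, and define $e_i^*$ by
\[
\lambda e_i^*(t)=C_2\delta\,\tilde e_i(t)
+\frac{\lambda-C_2\delta}{B_i^\sharp}\int\beta_i^\sharp(x',t)\,dx' .
\]
Put $V=K_0+\sum_i(W_i+K_i)$ and $\beta^\sharp=\sum_i\beta_i^\sharp$. At each
point at most three terms of $V$ are nonzero, so $3V_x^2$ is at most $9$ times
the sum of the squares of their derivatives. Insert \eqref{K0}, \eqref{West}
and \eqref{Kest} in \eqref{RUV}. We have
\[
b_ie_i+C_2\delta B_i\omega\tilde e_i+Z=b_ie_ih+C_2\delta E\quad\text{on }J_i,
\]
so the terms containing $E$ cancel. By \eqref{newsource} we obtain, for large
$N$,
\[
\cR[U+V]\ge\sigma+\beta^\sharp(x,t)+\beta^\sharp(x-1,t)
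+(\lambda-C_2\delta)\,\omega(x)\sum_i\frac{B_i}{B_i^\sharp}
\int\beta_i^\sharp(x',t)\,dx' .
\]
As $B_i^\sharp\to B_i$, this exceeds $F_{\beta^\sharp,\lambda-C_0\delta}$, and
$\iint\beta^\sharp\to\iint\beta$. The $W_i$ have disjoint time supports. So the
bounds for $V$ follow from \eqref{Wnorm} and \eqref{Wmass}, after enlarging
$C_0$.
\end{proof}

We now apply the lemma about $1/\delta$ times. The integrals $\iint V_x^2$ add
up to a fixed amount, while the squares of the norms $\norm V_*$ add up to
$O(\delta^{1/2})$.

\begin{proposition}[many frequencies]\label{propmany}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let
$\Omega$ be a bounded open rectangle, let $U\in C^\infty(\Omega)$, and suppose
that $\cR[U]$ is positive and integrable on $\Omega$. For every $\eps>0$ there
is $V\in C_c^\infty(\Omega)$ such that $\cR[U+V]>0$ on $\Omega$ and
\[
\norm V_*\le\eps,\qquad\Big|\iint U_xV_x\Big|\le\eps,\qquad
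\iint V_x^2\ge c_0\iint_\Omega\cR[U].
\]
\end{proposition}
\begin{proof}
Choose finitely many disjoint closed rectangles $\Omega_j\subset\Omega$ and
constants $\rho_j>0$ such that $\cR[U]>\rho_j$ on $\Omega_j$ and
$\sum\rho_j|\Omega_j|\ge\frac12\iint\cR[U]$. It suffices to find, on each
$\Omega_j$, a perturbation that preserves positivity, has
$\iint V_x^2\gtrsim\rho_j|\Omega_j|$, and has arbitrarily small norm
$\norm V_*$. The bound for $\iint U_xV_x=-\iint U_{xx}V$ then follows. The
scaling $U\mapsto LU(Lx,L^3t)$ preserves $\iint\cR[U]$ and $\iint U_x^2$. So we
may assume that $\Omega_j=\overline{\Omega_0}$, and that $\cR[U]>\rho$ there.

Take a source $\beta\le\rho/2$ with $\iint\beta\ge\rho|J|/8$. Then
$F_{\beta,1}\le\rho$. Let $n$ be large and $\delta=1/(C_0n)$. Apply Lemma
\ref{lemstep} successively with $\lambda=1,1-\frac1n,\dots,\frac1n$, obtaining
$V^1,\dots,V^n$. Their sum $V$ satisfies $\cR[U+V]>0$.

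At step $m$ the smooth function $S=V^1+\dots+V^{m-1}$ is already fixed, and
\[
|\langle V^m(t),S(t)\rangle_{H^{1/4}}|\le\gamma\norm S_{L^\infty_tH^{1/2}_x},
\qquad\Big|\iint V^m_xS_x\Big|\le\gamma\norm{S_{xx}}_{L^1_tL^2_x}.
\]
By choosing $\gamma$ small at each step, we make these cross terms as small as
we please, and we keep the integral of every source above $\frac12\iint\beta$.
Then
\[
\norm V_*^2\le2nC_0^2\delta^{3/2}\les n^{-1/2},\qquad
\iint V_x^2\ge\tfrac14nc_1\delta\iint\beta\gtrsim\rho|\Omega_0| .\qedhere
\]
\end{proof}

\begin{corollary}\label{corit}
Under the same assumptions there is a sequence $V^{(m)}\in C_c^\infty(\Omega)$,
convergent in $C_tH^{1/4}_x\cap L^2_tH^1_x$ to a limit $V$, such that
\[
\cR[U+V^{(m)}]\to0\text{ in }L^1(\Omega),\qquad\norm V_*\le\eps,\qquad
\iint V_x^2\les\iint_\Omega\cR[U].
\]
\end{corollary}
\begin{proof}
Let $U^0=U$, and let $U^{m+1}=U^m+V^m$ be given by Proposition \ref{propmany}
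with a parameter $\eps_m$. Write $R_m=\iint_\Omega\cR[U^m]>0$, and take
$\eps_m\le\min(2^{-m-1}\eps,c_0R_m/6)$. Integrating \eqref{RUV} gives
\[
0<R_{m+1}\le(1+c_0)R_m-3\iint(V^m_x)^2\le(1-2c_0)R_m .
\]
So $R_m$ decays geometrically, and $\iint(V_x^m)^2\le R_m$. Take
$V^{(m)}=U^m-U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN}]
Suppose that $U$ is smooth on $\R\times(0,T)$, that
$U_x\in C([0,T];H^{-3/4})$, that $\cR[U]>0$, and that
\begin{equation}\label{start}
\sup_n\iint_{\Omega^n}\big(\cR[U]+U_x^2\big)<\infty,\qquad
\Omega^n=(n,n+1)\times(0,T).
\end{equation}
Apply Corollary \ref{corit} on each $\Omega^n$, with parameter
$2^{-|n|}\eps/6$, and call the limits $V_n$. The approximating functions are
smooth on $\R\times(0,T)$. Their $x$-derivatives converge in $L^2_{\loc}$, and
their residuals $\cR$ tend to $0$ in $L^1_{\loc}$. Hence
\[
u=U_x+\sum_n\px V_n
\]
is a weak solution. It lies in $C([0,T];H^{-3/4})$, within $\eps/2$ of $U_x$.
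It satisfies $u(0)=U_x(0)$ and
$\iint_{\Omega^n}u^2\les\iint_{\Omega^n}(\cR[U]+U_x^2)$. It remains to choose
$U$.

For (b), take $U=e^{-1/t}\sech x$. Since $|\sech'''|\le5\sech$ and
$(\sech')^2\le\sech$, we have $\cR[U]\ge(t^{-2}-8)U>0$ for $t<1/3$. Both
$\cR[U]$ and $U_x^2$ are integrable on $\R\times(0,\frac13)$, so $u\in L^2$.
For small $\eps$ the solution is nonzero.

For (a), let $u^\circ=\cS(t)v(0)$. Let $U^\circ$ be a distribution with
$U^\circ_x=u^\circ$ and $U^\circ_t=3(u^\circ)^2-u^\circ_{xx}$. Split it as
$U^{\rm hi}+U^{\rm lo}$ with $U^{\rm hi}=\px^{-1}(1-P_1)u^\circ$. On bounded
time intervals, $U^{\rm hi}$ is by \eqref{guo} a sum of uniformly continuous
functions that converges in $L^6_tL^\infty_x$. The function $U^{\rm lo}$ is
uniformly continuous, since by Lemma \ref{lemflow}
\[
U^{\rm lo}_x=P_1u^\circ\in L^\infty,\qquad
U^{\rm lo}_t=P_1\big(3(u^\circ)^2-u^\circ_{xx}\big)\in L^\infty_xL^{9/8}_t .
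\]
So there are space-time mollifications $U^j$ of $U^\circ$, $j\ge0$, with
nonnegative kernels of radius at most $2^{-j}$, such that on $[0,T]$
\[
\norm{U^j-U^\circ}_{L^1_tL^\infty_x}\le4^{-j},\qquad
\norm{U^j_x-u^\circ}_{L^\infty_tH^{-3/4}_x}\le2^{-j}.
\]
We have $\cL U^j=3m_j$, where $m_j$ is the same mollification of
$(u^\circ)^2$.

Let $(\chi_j)$ be a smooth partition of unity on $(0,T]$, with $\chi_j$
supported in $[2^{-j-1}T,2^{-j+1}T]$ and $|\chi_j'|\les2^j$. Put
$U^\flat=\sum_j\chi_jU^j$. Then $U^\flat_x$ extends to a curve in
$C([0,T];H^{-3/4})$ starting at $v(0)$, and
\[
\cR[U^\flat]=3\Big(\sum_j\chi_jm_j-(U^\flat_x)^2\Big)
+\sum_j\chi_j'\,(U^j-U^\circ).
\]
The first term is nonnegative by Jensen's inequality. Lemma \ref{lemflow} and
H\"older's inequality give
\[
\sup_x\int_0^T\sum_j\chi_jm_j\,dt\les\sum_j2^{-j/9}<\infty .
\]
The second term is in $L^1_tL^\infty_x$. Its sup norm in $x$ is continuous on
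$(0,T]$, because $\sum\chi_j'=0$ and each $U^j_t$ is bounded. So that norm has
a smooth integrable majorant.

Derivatives of test functions are dense in $H^{-3/4}$, and $U^\flat_x-v$
vanishes at $t=0$. So there is $\Theta\in C_c^\infty(\R\times(0,\infty))$ with
\[
\sup_{0\le t\le T}\norm{U_x^\flat+\Theta_x-v}_{H^{-3/4}}\le\eps/2 .
\]
Adding $\Theta$ changes $\cR$ by a bounded function, and adding a function
$c(t)$ increases it by $c'(t)$. Hence there is a smooth $c$ with
$c'\in L^1(0,T)$ such that $U=U^\flat+\Theta+c(t)$ satisfies $\cR[U]>0$ and
\eqref{start}. This proves (a).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BIT} A. Babin, A. Ilyin, E. Titi, On the regularization mechanism for
the periodic Korteweg-de Vries equation, Comm. Pure Appl. Math. 64 (2011).
\bibitem{Be} C. Bennewitz, A proof of the local Borg-Marchenko theorem, Comm.
Math. Phys. 218 (2001).
\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain
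lattice subsets and applications to nonlinear evolution equations II, Geom.
Funct. Anal. 3 (1993).
\bibitem{BK} T. Buckmaster, H. Koch, The Korteweg-de Vries equation at $H^{-1}$
regularity, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).
\bibitem{CL} A. Cheskidov, X. Luo, Sharp nonuniqueness for the Navier-Stokes
equations, Invent. Math. 229 (2022).
\bibitem{Ch} M. Christ, Nonuniqueness of weak solutions of the nonlinear
Schr\"odinger equation, preprint (2005).
\bibitem{CCT} M. Christ, J. Colliander, T. Tao, Asymptotics, frequency
modulation, and low regularity ill-posedness for canonical defocusing
equations, Amer. J. Math. 125 (2003).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao,
Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$,
J. Amer. Math. Soc. 16 (2003).
\bibitem{CET} P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy
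conservation for solutions of Euler's equation, Comm. Math. Phys. 165 (1994).
\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi, The Euler equations as a
differential inclusion, Ann. of Math. 170 (2009).
\bibitem{GMPR} N. Gismondi, K. Ma, M. Pathak, A. F. Radu, Non-unique solutions
to the periodic gKdV equation, arXiv:2606.06916.
\bibitem{Guo} Z. Guo, Global well-posedness of Korteweg-de Vries equation in
$H^{-3/4}(\R)$, J. Math. Pures Appl. 91 (2009).
\bibitem{IKT} A. Ionescu, C. Kenig, D. Tataru, Global well-posedness of the
KP-I initial-value problem in the energy space, Invent. Math. 173 (2008).
\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, A bilinear estimate with
applications to the KdV equation, J. Amer. Math. Soc. 9 (1996).
\bibitem{KMV} R. Killip, J. Murphy, M. Vi\c san, Invariance of white noise for
KdV on the line, Invent. Math. 222 (2020).
\bibitem{KV} R. Killip, M. Vi\c san, KdV is well-posed in $H^{-1}$, Ann. of
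Math. 190 (2019).
\bibitem{Ki} N. Kishimoto, Well-posedness of the Cauchy problem for the
Korteweg-de Vries equation at the critical regularity, Differential Integral
Equations 22 (2009).
\bibitem{KKL} F. Klaus, H. Koch, B. Liu, Well-posedness for the KdV hierarchy,
preprint (2023).
\bibitem{Mi} R. Miura, Korteweg-de Vries equation and generalizations I,
J. Math. Phys. 9 (1968).
\bibitem{Mo} L. Molinet, A note on ill posedness for the KdV equation,
Differential Integral Equations 24 (2011).
\bibitem{Ou} Z. Ouyang, Unconditional uniqueness of KdV and mKdV Green
solutions at low regularity, arXiv:2611.09885.
\bibitem{Zh} Y. Zhou, Uniqueness of weak solution of the KdV equation, Int.
Math. Res. Not. (1997).
\end{thebibliography}
\end{document}
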